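\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\title{An exponential bound on the number of veering triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed hyperbolic 3-manifold of volume $V$ carries at most $\exp(10^{10}V)$ pseudo-Anosov flows without perfect fits, and that the same bound holds for the veering triangulations of a cusped hyperbolic 3-manifold. Both counts are up to isotopy. Consequently, a closed 3-manifold triangulated by $t$ tetrahedra carries at most $\exp(10^{10}t)$ such flows. This answers a question of Barthelm\'e, Tsang and Zung. For flows, exponential dependence on the volume is optimal.
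\end{abstract}

\maketitle

\section{Introduction}

A classification of the pseudo-Anosov flows on a closed 3-manifold starts with two counting problems. The qualitative one is the \emph{Finiteness Conjecture}, which predicts that there are finitely many such flows up to orbit equivalence. The quantitative one asks how their number depends on the manifold.

The first problem has advanced quickly. Barthelm\'e--Tsang--Zung \cite{BTZ} proved finiteness for veering triangulations and for flows without perfect fits. They built on contact-geometric work of Barthelm\'e--Bowden--Mann, Zung, Baldwin--Sivek--Zung and Chaidez--Pan, and on Li's theorem on singular orbits \cite{Li}. Gabai--Li \cite{GL} then proved the conjecture for closed hyperbolic manifolds. Bowden--Colin \cite{BC} gave another proof for Anosov flows, and some pseudo-Anosov flows, on these manifolds. See also \cite{BP} for graph manifolds and \cite{LT} for flows almost transverse to a fixed foliation.

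This article is about the second problem. The proofs in \cite{BTZ,GL,BC} pass to limits of laminations or compare flows with contact structures. To our knowledge, they have not yielded a numerical bound in terms of the size of the manifold. The paper \cite{BTZ} ends by asking for one.

\begin{quest}[{\cite[Question 6.6]{BTZ}}]\label{q:main}
Is the number of pseudo-Anosov flows without perfect fits on a closed 3-manifold bounded by an explicit exponential function of the number of tetrahedra in a triangulation?
\end{quest}

We prove a stronger bound, which involves only the volume. Two flows are \emph{isotopically equivalent} if some homeomorphism isotopic to the identity takes the oriented orbits of one to those of the other.

\begin{thm}\label{thm:main}
A closed hyperbolic 3-manifold $M$ carries at most $\exp(10^{10}\vol(M))$ pseudo-Anosov flows without perfect fits, up to isotopy equivalence.
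\end{thm}

Infinitely many hyperbolic manifolds have volume below a given large constant. So even the existence of a bound depending only on the volume does not follow from finiteness on each manifold. The uniformity lets us pass to cusped manifolds by Dehn filling.

\begin{thm}\label{thm:veering}
An orientable cusped hyperbolic 3-manifold $Q$ of finite volume admits at most $\exp(10^{10}\vol(Q))$ veering triangulations, up to isotopy.
\end{thm}

Only hyperbolic manifolds admit veering triangulations \cite{HRST}, so this is a uniform and effective form of \cite[Theorem 1.1]{BTZ}. We also obtain a positive answer to Question \ref{q:main}.

\begin{cor}\label{cor:tet}
A closed 3-manifold with a triangulation by $t$ tetrahedra carries at most $\exp(10^{10}t)$ pseudo-Anosov flows without perfect fits, up to isotopy equivalence.
\end{cor}

We have not tried to optimize the constant. Examples of Dunfield--Ramakrishnan \cite{DR} show that the form of the bound in Theorem \ref{thm:main} is correct.

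\begin{prop}\label{prop:lower}
For all large $n$, some closed hyperbolic 3-manifold of volume less than $4n$ carries at least $2^{n+1}$ isotopically inequivalent pseudo-Anosov flows without perfect fits.
\end{prop}

The strategy is to describe each flow by a word of length $O(\vol(M))$. The \emph{toggle} tetrahedra of its veering triangulation are the vertices of a $4$-valent graph, and they determine the flow. A Gauss--Bonnet argument shows that an essential surface $\Sigma$ needs to cross this graph only $O(|\chi(\Sigma)|)$ times. Applied to equidistributed Kahn--Markovi\'c surfaces, this lets us draw the graph in $M$ with total length $O(\vol(M))$. An isoperimetric inequality in the graph bounds its number of vertices and pushes it out of the Margulis tubes. One difficulty remains: many vertices may land near one point of $M$, and the ways of joining them could grow factorially. The cyclic order at infinity of the orbit space removes this factor.

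\begin{rmk}[Relation to earlier work]
We use neither contact homology nor any of the finiteness theorems above, but several ingredients have precedents. Combinatorial area is due to Casson and Lackenby \cite{Lac}. Our angles are a degenerate angle structure of the kind studied in \cite{FG13}, and they reflect the shearing decomposition of \cite{SS}. A linear relation between the number of toggles and the volume was observed experimentally by Worden \cite{Wor}. The use of equidistributed surfaces follows the circle of ideas in \cite{CMN,Lab}. Lemma \ref{lem:sing} is a version of the Gabai--Oertel bound on degeneracy slopes. Lemma \ref{lem:straighten} is a weighted relative of the joint displacement estimates in \cite{BF}. Counting by means of a net in the thick part is modeled on \cite{BGLM}.
\end{rmk}

\section{Pseudo-Anosov flow}

\subsection{Preliminaries}

Unless stated otherwise, $M$ is a closed oriented hyperbolic 3-manifold of volume $V$, the group $\Gamma=\pi_1(M)$ acts on $\HH$, and $\phi$ is a pseudo-Anosov flow on $M$ without perfect fits. We refer to \cite{BM} for background.

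The orbit space $\cO$ of $\phi$ is an oriented plane with an action of $\Gamma$ and two invariant singular foliations. We draw stable leaves vertically and unstable leaves horizontally. A leaf contains at most one singular point, and two leaves meet at most once. A simple closed curve made of four segments, alternately stable and unstable, bounds a \textbf{rectangle}. This is a disc with product foliations, so it has no singular point in its interior.

A \textbf{prong} is a half-leaf issuing from a singular point $p$. Stable and unstable prongs alternate around $p$, and there are at least three of each. We write $\alpha[j]$ for the $j$-th prong counterclockwise from $\alpha$, and $\alpha^+=\alpha[1]$. The region between $\alpha$ and $\alpha^+$ is a \textbf{quadrant}. The complementary regions of the stable leaf of $p$ are its \textbf{stable sectors}. Any finitely many prongs are properly embedded rays, disjoint outside a compact set. Hence the set of all prongs has a $\Gamma$-invariant cyclic order.

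An \textbf{edge rectangle} has singular points at two opposite corners. A \textbf{face rectangle} has a singular point at one corner, its \textbf{apex}, and one inside each of the two sides not containing that corner. These last two points span its \textbf{base}. A \textbf{maximal rectangle} has a singular point inside each side.

As in \cite{BTZ}, veering triangulations are cooriented. We use the following correspondence. For (1) see \cite[Section 4]{LMT23}, and for (2) and (3) see \cite[Theorem 5.2]{BTZ} and \cite[Chapter 2]{Tsa}.

\begin{thm}[Agol--Gu\'eritaud, Schleimer--Segerman]\label{thm:corr}\
\begin{enumerate}
\item The manifold $M^\circ=M\setminus\sing(\phi)$ has a veering triangulation $\tau=\tau(\phi)$. Let $\widetilde\tau$ be its lift to the complement of the singular orbits in $\HH$. The edges, faces and tetrahedra of $\widetilde\tau$ correspond equivariantly to the edge, face and maximal rectangles, with incidence given by inclusion. The colors are the signs of the slopes of the edges. The coorientation records which foliation is stable.
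\item An orbit equivalence from $\phi$ to $\psi$ carries $\tau(\phi)$ to $\tau(\psi)$, up to isotopy in the drilled manifold. Conversely, a homeomorphism of $M$ taking $\sing(\phi)$ and $\tau(\phi)$ to $\sing(\psi)$ and $\tau(\psi)$ is isotopic to an orbit equivalence.
\item Let $\tau$ be a veering triangulation of $Q$. Let $s$ be a choice of slope on each cusp, meeting the ladderpole curve at least three times. Then $\tau=\tau(\phi)$ for a pseudo-Anosov flow $\phi$ without perfect fits on the Dehn filling $Q(s)$, whose singular orbits are the cores.
\end{enumerate}
\end{thm}

\subsection{The toggle graph}

Label the singular points on the top, bottom, left and right sides of a maximal rectangle by $N,S,W,E$. This is well defined up to a half-turn. Each of these vertices has an \textbf{inward prong}, pointing into the rectangle. The edges $NS$ and $WE$ are the \textbf{diagonals}, and the other four edges are \textbf{equatorial}. The tetrahedron is a \textbf{toggle} if its diagonals have slopes of opposite signs, and a \textbf{fan} otherwise.

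The following standard facts can be read off from the rectangles. See \cite[Section 2]{FG13} and \cite[Section 4]{LMT23}.

\begin{enumerate}
\item[(T1)] Each vertex $p$ of a tetrahedron is the apex of exactly one of its faces, the \textbf{pole face} at $p$. The other two faces containing $p$ are the \textbf{rungs} at $p$. The four faces of a toggle have distinct bases. A fan has only two bases. They are opposite equatorial edges, and each is the base of both faces containing it.

\item[(T2)] An edge $e$ is a diagonal of exactly two tetrahedra. These divide the other tetrahedra around $e$ into two \textbf{sides}. On one side, let $r_0,\dots,r_{k+1}$ be the third vertices of the successive faces containing $e$. Then $e$ is the base of exactly the faces given by $r_1,\dots,r_k$. If $k=0$, the side is a single fan, of which $e$ is not a base. If $k\geq1$, it consists of a toggle, then $k-1$ fans with bases $e$ and $r_ir_{i+1}$, then another toggle. Such a side is called a \textbf{run}.

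\item[(T3)] The edges at $p$ in a given quadrant form a bi-infinite \textbf{staircase}, with decreasing widths and increasing heights. Consecutive edges span the faces with apex $p$ in that quadrant. Each such face is a pole face of exactly two tetrahedra, whose inward prongs at $p$ are the two prongs bounding the quadrant.

\item[(T4)] The tetrahedra with inward prong $\alpha$ at $p$, ordered by their extent along $\alpha$, form a bi-infinite sequence called the \textbf{ladder} of $\alpha$. Consecutive terms share a rung at $p$. The stabilizer of $\alpha$ is infinite cyclic and translates the ladder. The pole faces at $p$ lie in the two quadrants adjacent to $\alpha$, and both quadrants occur. A term is a toggle exactly when its pole face lies in a different quadrant from that of the preceding term.
\end{enumerate}

In particular, for each quadrant adjacent to $\alpha$, every period of the ladder contains a toggle whose pole face lies in that quadrant.

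\begin{defn}
The \textbf{toggle graph} $\cG$ has the toggles of $\widetilde\tau$ as vertices and the runs as edges. We write $K$ for the number of $\Gamma$-orbits of toggles.
\end{defn}

The graph $\cG$ is $4$-valent, not necessarily connected, and $\Gamma$ acts freely on it with $2K$ orbits of edges. The toggles in a ladder form an embedded bi-infinite path in $\cG$. Each run lies in exactly two of these paths, one for each end of its base. Each toggle lies in four ladders and each ladder has at least two toggles per period, so there are at most $2K$ orbits of prongs.

\begin{lem}\label{lem:sparse}
If $B$ is a finite set of toggles, at least $|B|/6$ singular points are vertices of members of $B$.
\end{lem}

\begin{proof}
Fix a point $o\in\cO$ lying on no singular leaf. Let $pq$ be an edge whose rectangle has a side on the prong $\alpha$ at $p$. Say that $o$ is \emph{past $q$ along $\alpha$} if every nonsingular leaf crossing that side separates $p$ from $o$. This forces $\alpha$ to bound the quadrant at $p$ containing $o$. It also implies that $o$ is past each point of the same staircase with smaller extent along $\alpha$.

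Let $\sigma$ be a toggle with pole face $pqq'$ and inward prong $\alpha$ at $p$. Call $\sigma$ \emph{visible from $p$} if one of the following holds:
\begin{enumerate}
\item[(a)] $o$ is past exactly one of $q,q'$ along $\alpha$;
\item[(b)] $o$ is past both $q$ and $q'$ along both prongs bounding their quadrant.
\end{enumerate}
We show that at most six toggles are visible from any $p$, and that each toggle is visible from one of its vertices. The lemma follows.

In case (a) there are two choices of $\alpha$ and two choices of adjacent quadrant, and these determine $\sigma$. In case (b) the quadrant is the one containing $o$. Suppose that two of its faces satisfy (b). Then $o$ is past three consecutive staircase points $q_1,q_2,q_3$ along both prongs. Choose a nonsingular stable leaf $\lambda$ crossing the horizontal prong between the widths of $q_2$ and $q_1$. Choose a nonsingular unstable leaf $\mu$ crossing the vertical prong between the heights of $q_2$ and $q_3$. They are disjoint, since otherwise they would bound a rectangle with $q_2$ in its interior. Both separate $p$ from $o$, so one separates $p$ from the other. This is impossible, as each is joined to $p$ by a segment of a prong that misses the other. So (b) holds for at most one face, and hence for at most two toggles.

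Now let $\sigma$ be any toggle. After a reflection, its rectangle has coordinates with
\[
x(W)<x(N)<x(S)<x(E),\qquad y(S)<y(W)<y(E)<y(N).
\]
The pole faces at $S,W,N,E$ have bases $WN$, $NE$, $ES$, $SW$ respectively. There is $y_0\in[y(S),y(N)]$ such that, among the nonsingular horizontal leaves crossing the rectangle, $o$ is above those of height less than $y_0$ and below those of height greater than $y_0$. Define $x_0$ similarly.

If $y(W)\leq y_0<y(N)$, then (a) holds at $S$. If $y(S)<y_0\leq y(E)$, then (a) holds at $N$. These cases cover all $y_0\in(y(S),y(N))$. Likewise, if $x_0\in(x(W),x(E))$, then (a) holds at $W$ or $E$. Otherwise $(x_0,y_0)$ is a corner. For the northwest, northeast, southeast and southwest corners, (b) holds at $S$, $W$, $N$ and $E$ respectively.
\end{proof}

\begin{cor}\label{cor:cheeger}
Every nonnegative summable function $u$ on the toggles satisfies
\[
\sum_x u(x)\leq 6\sum_{\text{runs }xy}|u(x)-u(y)|.
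\]
If instead $u\geq0$ is invariant under an infinite cyclic subgroup of $\Gamma$ and is supported on finitely many of its orbits, the same holds with both sums taken over orbits.
\end{cor}

\begin{proof}
A finite set $B$ of toggles meets at least $|B|/6$ ladders, by Lemma \ref{lem:sparse}. Each of these paths leaves $B$ in both directions, and each run lies in two of them. So at least $|B|/6$ runs have exactly one end in $B$. Integrating over the superlevel sets of $u$ gives the first claim. For the second, restrict $u$ to $m$ consecutive translates of a fundamental set for its support, and let $m\to\infty$. The error on the right side is bounded independently of $m$.
\end{proof}

\subsection{Recovering the flow}

The \textbf{symbol} of a toggle consists of its four inward prongs, in their cyclic order around its rectangle, and the sign of the slope of $NS$.

\begin{prop}\label{prop:determine}
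Let $\phi$ and $\psi$ be pseudo-Anosov flows without perfect fits on $M$. Suppose there is a $\Gamma$-equivariant bijection between their prongs that preserves stability, commutes with $\alpha\mapsto\alpha^+$, and matches the symbols of toggles. Then $\phi$ and $\psi$ are isotopically equivalent.
\end{prop}

\begin{proof}
The bijection identifies the singular points and quadrants of the two flows. A symbol determines the equatorial edges of the toggle and the quadrants they occupy at their endpoints. For each of these edges it also determines the side containing the toggle, and whether the toggle is first or last in that run. So the runs of $\phi$ and $\psi$ correspond, with the same base and the same two end toggles.

Consider a run with base $pq$. Say $q$ is northeast of $p$ and the run lies to the northwest. Let $r_1,\dots,r_k$ be the apexes of its faces for $\phi$, and $r'_1,\dots,r'_l$ those for $\psi$. We know that $r_1=r'_1$ and $r_k=r'_l$.

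Each $r_ir_{i+1}$ is a base of a fan of $\phi$. By (T2) it is an equatorial edge of a toggle, so it is also an edge for $\psi$, in the same quadrants. For $1<i<k$, the edges $r_ir_{i-1}$ and $r_ir_{i+1}$ lie in the southwest and northeast quadrants at $r_i$, on either side of the southeast quadrant. Hence, for $\psi$ too, each of the two leaves of $r_i$ separates $r_{i-1}$ from $r_{i+1}$. Since leaves of one foliation are disjoint, it then separates $r_h$ from $r_j$ whenever $h<i<j$.

Work in the orbit space of $\psi$. The points $r_1$ and $r_k$ are joined to the leftward prong of $q$ by vertical segments. So the stable leaf of $r_i$ crosses that prong between these segments. Similarly, the unstable leaf of $r_i$ crosses the upward prong of $p$ between the heights of $r_1$ and $r_k$. These four leaves bound a rectangle, with one corner at $r_i$ and the opposite one at the northwest corner of the rectangle of $pq$. Add the rectangle of $pq$ and the two adjacent strips, which lie in the rectangles of the end toggles. The result is a face rectangle with apex $r_i$ and base $pq$. Thus $r_i$ is one of the $r'_j$. By symmetry the two sequences have the same terms, and by the separation property they have the same order.

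The fans therefore correspond as well, and we obtain an equivariant isomorphism $\widetilde\tau(\phi)\to\widetilde\tau(\psi)$ of veering triangulations. The induced map of drilled manifolds preserves meridians, since these generate the peripheral loops that lift to loops in $\HH$. It thus extends to a homeomorphism of $M$ homotopic to the identity. This homeomorphism is isotopic to the identity by \cite{GMT}, and Theorem \ref{thm:corr}(2) applies.
\end{proof}

The next lemma shows that toggles can be recognized from a linear amount of data.

\begin{lem}\label{lem:word}
Let $X_0$ be a finite set of prongs, called \emph{main}, and let $X=\{\alpha[j]:\alpha\in X_0,\ -2\leq j\leq3\}$. List $X$ in cyclic order, starting anywhere. For each entry, record whether it is stable, whether it is main, and whether it is the first, the last or an intermediate entry among those in its leaf.

The resulting word, in an alphabet of $12$ letters, determines the position of $\alpha^+$ for each main $\alpha$. It also determines, in terms of positions, the symbols of all toggles whose four inward prongs are main.
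\end{lem}

\begin{proof}
Stable leaves are disjoint, so the partition of the stable entries into leaves is noncrossing. It is therefore determined by the word. The same is true of the unstable entries.

A stable and an unstable leaf in the list belong to the same singular point if and only if three entries of one alternate with three entries of the other. Indeed, six consecutive prongs at one point do alternate. If the singular points differ, the leaves cross at most once, so the unstable leaf meets at most two sectors of the stable one. We thus recover the grouping of $X$ by singular points, and with it the entries $\alpha[j]$ for main $\alpha$ and $|j|\leq2$.

For main $\alpha$, consider the line $L(\alpha)=\alpha[-1]\cup\alpha[1]$. Let $\alpha_i$, $i\in\mathbb Z/4$, be main prongs at distinct points, alternately stable and unstable. They are the successive inward prongs of a maximal rectangle exactly when, for every $i$:
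\begin{itemize}
\item $L(\alpha_i)$ crosses $L(\alpha_{i+1})$;
\item $\alpha_i$ lies between $L(\alpha_{i-1})$ and $L(\alpha_{i+1})$;
\item $\alpha_i$ lies on the side of $L(\alpha_i)$ containing $L(\alpha_{i+2})$.
\end{itemize}
These conditions, and the direction in which the $\alpha_i$ go around the rectangle, depend only on the cyclic order of $X$. Finally, the slope of a diagonal such as $NS$ is determined by the stable sector of $S$ containing the inward prong of $N$. If $\alpha$ is the inward prong of $S$, this sector is bounded by $\alpha$ and one of $\alpha[\pm2]$, so it too can be read from the cyclic order.
\end{proof}

\section{Surfaces}

\subsection{Nearly geodesic surfaces}

The surfaces in the next theorem are built by the method of Kahn--Markovi\'c \cite{KM}. Their equidistribution is a case of \cite[Theorem 1.1]{AlA}, which follows earlier work of Labourie \cite{Lab} and Lowe--Neves. The curvature estimate is due to Seppi \cite{Sep}.

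\begin{thm}\label{thm:equi}
There are quasi-Fuchsian minimal immersions $\Sigma_n\to M$ of closed connected orientable surfaces with the following properties. Their principal curvatures tend uniformly to $0$. Their normalized area measures on the bundle of tangent $2$-planes of $M$ converge weakly to the homogeneous probability measure.
\end{thm}

We index the lifts of $\Sigma_n$ to $\HH$ by $\Gamma/\pi_1(\Sigma_n)$.

\begin{lem}\label{lem:crofton}
For large $n$, the lifts of $\Sigma_n$ are properly embedded planes, and any two points $v,w\in\HH$ are separated by at least $\frac{|\chi(\Sigma_n)|}{V}(\dist(v,w)-1)$ of them.
\end{lem}

\begin{proof}
Suppose the principal curvatures are bounded in absolute value by $\tanh\delta<1/2$. By \cite{Eps}, each lift is a properly embedded plane, and the signed distance $r$ to it is smooth. The level sets of $r$ have principal curvatures at least $\tanh(r-\delta)$. Hence $u=\sinh(r-\delta)$ satisfies $u''\geq u$ along geodesics. If a geodesic crosses the lift into $\{r>0\}$ at time $0$, at an angle $\theta>\pi/6$, then for $t>0$
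\[
u(t)\geq-\sinh\delta\cosh t+\cosh\delta\sin\theta\sinh t>-\sinh\delta .
\]
So it never returns. By symmetry, it meets the lift exactly once.

For a unit geodesic segment $\gamma$, consider the pairs $(x,\Pi)$ consisting of a point and a tangent plane at it. Let $U_\gamma$ be the set of pairs such that the geodesic plane tangent to $\Pi$ crosses the interior of $\gamma$, at an angle greater than $\pi/6$ and at distance less than $1$ from $x$. Give the pairs the product of volume and the uniform probability measure on planes. If $a_0$ is the area of a unit disc in $\mathbb H^2$, then $U_\gamma$ has measure $a_0\int_{1/2}^1s\,ds=3a_0/8$.

For one segment choose a continuous function $0\leq\eta_\gamma\leq1$, compactly supported in $U_\gamma$, with integral $a_0/3$. Transport it to all other segments by isometries. This family is compact modulo $\Gamma$. So the integral of $\eta_\gamma$ over all lifts of $\Sigma_n$ is $(a_0/3+o(1))\area(\Sigma_n)/V$, uniformly in $\gamma$.

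For large $n$, a lift that contributes to this integral crosses $\gamma$ at an angle greater than $\pi/6$. Its contribution comes from the intrinsic unit disc about the unique crossing point, so it is at most $a_0+o(1)$. Since $\area(\Sigma_n)\sim2\pi|\chi(\Sigma_n)|$, at least $|\chi(\Sigma_n)|/V$ lifts cross $\gamma$ at such an angle. Now divide the segment from $v$ to $w$ into unit segments and a remainder.
\end{proof}

\subsection{Intersections with singular orbits}

In the rest of this section, $M'$ is a finite cover of $M$ with the lifted flow. We let $\Sigma\subset M'$ be an embedded, closed, connected, orientable, incompressible surface of genus at least two. Isotope $\Sigma$ to meet the singular orbits transversely in the least possible number of points. Remove thin tubes around these orbits, and let $\Sigma^\circ$ be what remains of $\Sigma$.

\begin{lem}\label{lem:sing}
The surface $\Sigma^\circ$ is incompressible and boundary incompressible, and $|\chi(\Sigma^\circ)|\leq3|\chi(\Sigma)|$.
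\end{lem}

\begin{proof}
The boundary of a compressing disc for $\Sigma^\circ$ would bound a disc in $\Sigma$. Isotoping one disc to the other would remove intersection points. So $\Sigma^\circ$ is incompressible. It is not an annulus, and the drilled manifold is irreducible with torus boundary, so it is also boundary incompressible. Let $m$ be its number of boundary components. We may assume $m>0$.

Take the universal cover of the complement of the singular points in $\cO$. Add one point for each lift of a punctured neighborhood of a singular point, and call the set of added points $\Delta$. It is identified with the set of boundary planes in the universal cover of the drilled manifold. The stable prongs at $x\in\Delta$ cut the cover into sectors indexed by $\mathbb Z$. Let $j_x(y)$ be the index of the sector containing $y\in\Delta\setminus\{x\}$. A meridian at $x$ shifts $j_x$ by the number of stable prongs downstairs, which is at least $3$. We need two facts.

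First, say that $x$ \emph{centers} a triple of distinct points of $\Delta$ if those other than $x$ lie in distinct sectors at $x$. At most one point centers a given triple. Indeed, suppose $x$ does, and let $x'\neq x$. At least two points of the triple lie outside the sector of $x$ containing $x'$, and these lie in a single sector of $x'$.

Second, for fixed $a,b\in\Delta$, only finitely many $x$ have $|j_x(a)-j_x(b)|\geq2$. Join $a$ to $b$ by finitely many leaf segments, with the stable ones in nonsingular leaves. Each unstable segment meets the stable prongs of $x$ at most once. So two of these segments must cross different prongs of $x$. This happens for at most two points $x$ per pair of segments: if both segments meet the stable leaves of three points, they cross the middle leaf in the same prong.

Choose an ideal triangulation of $\Sigma^\circ$ and lift it to the universal cover of $\Sigma^\circ$. Since $\Sigma^\circ$ is essential, the vertices inject into $\Delta$. Fix a vertex $x$, whose stabilizer in $\pi_1(\Sigma^\circ)$ is generated by a meridian $\mu$. Define the \emph{jump} of an edge $ab$ not containing $x$ to be $|j_x(a)-j_x(b)|$. By the second fact, only finitely many edges modulo $\mu$ have jump at least $2$. So only finitely many of them lie beyond any given edge, as seen from $x$.

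We claim that beyond an edge of jump $d\geq1$ there are at least $d-1$ triangles centered by $x$. Induct on the number of edges of jump at least $2$ on or beyond it. For $d\geq2$, consider the next triangle. Either one of its other edges has jump $d$, or it is centered by $x$ and its other edges have positive jumps with sum at least $d$. In both cases the claim follows.

An edge of jump $d\geq1$ in the link of $x$ therefore accounts for $d$ triangles centered by $x$, including the triangle it spans with $x$. The jumps in one period of the link sum to at least $3$. By the first fact, no triangle of $\Sigma^\circ$ is counted twice as $x$ ranges over the $m$ orbits of vertices. There are $2|\chi(\Sigma^\circ)|=2|\chi(\Sigma)|+2m$ triangles, so $3m\leq2|\chi(\Sigma)|+2m$. Hence $m\leq2|\chi(\Sigma)|$.
\end{proof}

\subsection{Normal discs}

Truncate the tetrahedra of the lift of $\tau$ to $M'$. Each face becomes a hexagon with three \emph{interior} edges and three \emph{boundary} edges, one at each vertex. By \cite[Theorem 2.8]{FG09}, we can isotope $\Sigma^\circ$ to be normal. It then meets tetrahedra in discs, and hexagons and boundary triangles in arcs. No arc joins an edge to itself, and no arc in a hexagon joins two adjacent edges.

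Assign dihedral angles as follows:
\begin{itemize}
\item in a toggle, $\pi/2$ to the diagonals and $\pi/4$ to the equatorial edges;
\item in a fan, $0$ to the two bases and $\pi/2$ to the other four edges.
\end{itemize}
Opposite edges have equal angles, and the angles at each vertex sum to $\pi$. By (T2), each side of an edge has total angle $\pi/2$, so the angles around every edge sum to $2\pi$.

Suppose a disc $D$ crosses interior edges at $k$ points, with angles $\theta_1,\dots,\theta_k$, and has $b$ arcs in boundary triangles. Its \textbf{area} is
\[
a(D)=\sum_{i=1}^k(\pi-\theta_i)+\pi b-2\pi .
\]
The combinatorial Gauss--Bonnet formula \cite{Lac} gives $\sum_Da(D)=2\pi|\chi(\Sigma^\circ)|$. For a tetrahedron $\sigma$, let $A(\sigma)$ be the total number of arcs in hexagons over all discs of positive area in $\sigma$.

\begin{lem}\label{lem:discs}
All discs have nonnegative area, and $\sum_\sigma A(\sigma)\leq108|\chi(\Sigma)|$. A disc of area zero is one of the following:
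\begin{enumerate}
\item a triangle cutting off a vertex;
\item a bigon surrounding an interior edge;
\item in a fan with bases $vw$ and $v'w'$, a disc crossing $vv'$, $vw'$ and the boundary triangle at $w$;
\item in a fan, a quadrilateral separating the two bases.
\end{enumerate}
\end{lem}

\begin{proof}
All angles are at most $\pi/2$, so $a(D)\geq\frac\pi2k+\pi b-2\pi$.

If $b\geq2$, the area is positive unless $b=2$ and $k=0$, which gives (2). If $b=1$, let $w$ be the vertex whose boundary triangle is crossed. The two adjacent arcs end on the edges opposite to $w$ in two different faces, say on $vv'$ and $vw'$. So $k\geq2$. For $k\geq3$ the area is positive. For $k=2$ it equals the angle at $vw$, which gives (3). If $b=0$, the area is positive for $k\geq5$. Otherwise $D$ is a triangle, or a quadrilateral whose area is twice the angle at either edge it misses. This gives (1) and (4).

Areas are multiples of $\pi/4$. So a disc of positive area has $k+b\leq\frac2\pi a(D)+4\leq\frac{18}\pi a(D)$ arcs in hexagons. Summing gives $\sum A(\sigma)\leq36|\chi(\Sigma^\circ)|$, and Lemma \ref{lem:sing} finishes the proof.
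\end{proof}

Let $Z(\sigma)$ be the number of discs of type (4) in $\sigma$. It is zero for toggles.

We now give each arc in a hexagon a \textbf{preferred side}. An arc joining two interior edges prefers the side away from the corner it cuts off. An arc joining two boundary edges prefers the side away from the interior edge it cuts off. Any other arc runs from the boundary edge at a vertex to the opposite interior edge. If that vertex is an end of the base, the arc prefers the side containing the apex. If it is the apex, all such arcs in the hexagon prefer the same side, chosen arbitrarily.

No two arcs point away from each other. Indeed, the non-preferred side of an arc of the first or second kind contains only parallel arcs, and two disjoint arcs of the last kind are parallel. The arcs are dual to a tree, so some complementary region lies on the preferred side of all of them. Choose a point in this region, the \textbf{center} of the face. For a vertex $p$ of a face $f$, let $H(f,p)$ be the number of arcs having the whole boundary edge at $p$ on their non-preferred side.

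\begin{lem}\label{lem:heights}
Let $\sigma$ be a tetrahedron.
\begin{enumerate}
\item The centers of two faces of $\sigma$ are separated by at most $A(\sigma)+Z(\sigma)$ discs in $\sigma$. If the faces have the same base, they are separated by at most $A(\sigma)$ discs.
\item If $f,f'$ are the rungs and $f''$ is the pole face at a vertex $p$, then
\[
|H(f,p)-H(f',p)|\leq A(\sigma),\qquad |H(f'',p)-H(f,p)-Z(\sigma)|\leq A(\sigma).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Discs of positive area contribute at most $A(\sigma)$ to each quantity. We check the four types in Lemma \ref{lem:discs}.

A triangle or a bigon has all four centers on the side away from the vertex or edge that it cuts off. A triangle at $p$ contributes $1$ to $H(\cdot,p)$ on all three faces at $p$. Other triangles, and bigons, contribute $0$.

A disc of type (3) meets the two faces with base $vw$ in arcs that start at $w$ and prefer the apexes $v'$ and $w'$. It meets the face $vv'w'$ in an arc cutting off $v$. So all four centers lie on the side containing $v'w'$. It contributes $1$ to $H(\cdot,v)$ on all three faces at $v$, and $0$ at the other vertices.

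A disc of type (4) cuts off the apex of each face. It separates two centers exactly when the faces have different bases. It contributes $1$ to $H(f'',p)$, and $0$ to $H(f,p)$ and $H(f',p)$.
\end{proof}

\section{From pseudo-Anosov flow to short graph}

The \emph{thick part} of $M$ is the set where the injectivity radius is at least $0.05$. By Meyerhoff's bound $0.104$ on the Margulis constant \cite{Mey}, its complement lifts to disjoint tubes with infinite cyclic stabilizers. Fix a maximal $0.1$-separated subset of the thick part, and let $\cN\subset\HH$ be its preimage. This choice does not depend on the flow.

To record how the ladders fit around a singular point, we add some edges to $\cG$. For one prong $\alpha$ in each $\Gamma$-orbit, choose a toggle $x$ in the ladder of $\alpha$ and a toggle $y$ in the ladder of $\alpha^+$. The pairs $xy$ and their translates form a system of \textbf{bridges}. Let $\cG^+$ be the graph whose edges are the runs and the bridges. It has at most $4K$ orbits of edges. Its valence is at most $12$, since each of the four ladders through a toggle contributes at most two bridge ends there. Sums over $\cG/\Gamma$ or $\cG^+/\Gamma$ are taken over orbits of edges.

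The main step towards Theorem \ref{thm:main} is the following.

\begin{prop}\label{prop:short}
We have $K\leq10^7V$. Moreover, there are a system of bridges and an equivariant map $\iota$ from the toggles to $\cN$ such that
\[
\sum_{xy\in\cG^+/\Gamma}\dist(\iota x,\iota y)\leq10^8V .
\]
\end{prop}

The proof has three steps. Counting the lifts of a surface that separate two toggles gives a pseudometric in which $\cG^+$ is short. This pseudometric dominates hyperbolic distance up to an additive error, which we then make universal. Finally, Corollary \ref{cor:cheeger} bounds $K$ and the total depth of the toggles in the tubes.

\subsection{A pseudometric from surfaces}

Fix any equivariant map $F_0$ from the toggles to $\HH$.

\begin{lem}\label{lem:metric}
There are a system of bridges, a $\Gamma$-invariant pseudometric $d$ on the toggles and a constant $c$ such that
\[
\sum_{xy\in\cG^+/\Gamma}d(x,y)\leq3100\,V,
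\]
and $\dist(F_0x,F_0y)\leq d(x,y)+c$ for all toggles $x,y$.
\end{lem}

\begin{proof}
Take $\Sigma=\Sigma_n$ as in Lemma \ref{lem:crofton}. Its fundamental group is separable in $\Gamma$ \cite{Ago13}, so $\Sigma$ embeds in a finite cover $M'=\HH/\Gamma'$ \cite{Sco}. Isotope it there as in Section 3. Its preimage in $\HH$ is a union of disjoint planes. For faces $f,f'$ of $\widetilde\tau$, let $d'(f,f')$ be the number of these planes separating their centers, and put
\[
d_0(f,f')=\sum_{g\in\Gamma'\backslash\Gamma}d'(gf,gf').
\]
This is a $\Gamma$-invariant pseudometric. Replace $A$, $Z$ and $H$ by the corresponding sums over $\Gamma'\backslash\Gamma$. They become $\Gamma$-invariant, and the inequalities of Lemma \ref{lem:heights} persist, with (1) bounding $d_0$. By Lemma \ref{lem:discs},
\[
a:=\sum_{\sigma\in\tau}A(\sigma)\leq108|\chi(\Sigma)|.
\]
Choose a face of each toggle equivariantly, and use it to define $d_0$ on toggles. Put $d=Vd_0/|\chi(\Sigma)|$.

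The isotopy moves points a bounded distance, and the chosen centers are within bounded distance of the points $F_0x$. A ball of given radius meets boundedly many lifts of the minimal surface. Hence $d_0(x,y)$ differs by a bounded amount from the number of those lifts separating $F_0x$ from $F_0y$. Lemma \ref{lem:crofton} now gives $c$.

By Lemma \ref{lem:heights}(1), the $d_0$-length of a run is at most the sum of $A$ over its tetrahedra. A toggle lies in four runs and a fan in two. So the orbits of runs have total length at most $4a$.

It remains to choose the bridges. Let $\alpha$ be a prong at $p$, and let $\beta=\alpha^+$. Write $A(\alpha)$ for the sum of $A$ over one period of the ladder of $\alpha$. Let $h_\alpha$ be the value of $H(\cdot,p)$ on one of its rungs. By Lemma \ref{lem:heights}(2) and periodicity, every $\sigma$ in this ladder, with pole face $f$ at $p$, satisfies
\[
|H(f,p)-Z(\sigma)-h_\alpha|\leq A(\alpha).
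\]
The same holds for $\beta$.

By (T4), some toggle $x$ in the ladder of $\alpha$ has its pole face $f$ in the quadrant between $\alpha$ and $\beta$. The tetrahedron $\sigma$ on the other side of $f$ is in the ladder of $\beta$, and has the same pole face. Since $Z(x)=0$, we get
\[
0\leq Z(\sigma)\leq h_\alpha-h_\beta+A(\alpha)+A(\beta).
\]
Exchanging the roles of $\alpha$ and $\beta$ shows that $h_\alpha-h_\beta\leq A(\alpha)+A(\beta)$. Therefore $Z(\sigma)\leq2A(\alpha)+2A(\beta)$.

Let $y$ be the first toggle at or after $\sigma$ in the ladder of $\beta$, and take $xy$ as the bridge. Going from $x$ across $f$ and then along that ladder gives
\[
d_0(x,y)\leq A(\alpha)+A(\beta)+Z(\sigma)\leq3A(\alpha)+3A(\beta).
\]
The sum of $A(\alpha)$ over orbits of prongs is $4a$. So the orbits of bridges have total length at most $24a$. Altogether the $d_0$-length is at most $28a\leq3100|\chi(\Sigma)|$.
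\end{proof}

\subsection{Straightening}

We have no control on the constant $c$. The next lemma removes it.

\begin{lem}\label{lem:straighten}
There is an equivariant map $F$ from the toggles to $\HH$ such that
\[
\cosh\dist(Fx,Fy)\leq e^{d(x,y)}
\]
for all $x,y$. In particular, $\dist(Fx,Fy)\leq\frac1{100}+101\,d(x,y)$.
\end{lem}

\begin{proof}
For a toggle $x$ and $z\in\HH$, define
\[
\Psi_x(z)=\sup_y e^{-d(x,y)}\cosh\dist(z,F_0y).
\]
This is finite by Lemma \ref{lem:metric}. It is continuous and proper, so it attains a minimum $m_x>0$ at some point $Fx$.

Restrict $\Psi_x$ to a unit speed geodesic starting at $Fx$. Each function in the supremum solves $u''=u$. Hence, for $0<s<t$,
\[
m_x\sinh t\leq\Psi_x(s)\sinh t\leq m_x\sinh(t-s)+\Psi_x(t)\sinh s .
\]
Dividing by $\sinh s$ and letting $s\to0$ gives $\Psi_x(z)\geq m_x\cosh\dist(z,Fx)$ for all $z$. In particular the minimizer is unique, so $F$ is equivariant.

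Put $D=\dist(Fx,Fy)$. The triangle inequality gives $\Psi_y\geq e^{-d(x,y)}\Psi_x$. Evaluating at $Fy$, we get $m_y\geq e^{-d(x,y)}m_x\cosh D$. Multiply this by the same inequality with $x$ and $y$ exchanged to obtain $\cosh D\leq e^{d(x,y)}$. The last claim follows from convexity, which gives $\log\cosh D\geq\tanh(\frac1{100})(D-\frac1{100})$.
\end{proof}

\subsection{Leaving the thin part}

We will use the integral
\[
I=\int_{\HH}e^{-3\dist(z,w)}\,dz=\frac{8\pi}{15}.
\]

\begin{proof}[Proof of Proposition \ref{prop:short}]
Write $D(xy)=\dist(Fx,Fy)$. Apply Corollary \ref{cor:cheeger} to $u_z(x)=e^{-3\dist(z,Fx)}$, and integrate over $z$ in a fundamental domain for $\Gamma$. The left side integrates to $KI$. Moving a point along the segment from $Fx$ to $Fy$ shows that
\[
\int_{\HH}|u_z(x)-u_z(y)|\,dz\leq3I\,D(xy).
\]
Together with Lemmas \ref{lem:metric} and \ref{lem:straighten}, this gives
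\[
K\leq18\sum_{\cG/\Gamma}D\leq18\Big(\frac{2K}{100}+101\cdot3100\,V\Big).
\]
Hence $K\leq10^7V$. It follows that
\[
\sum_{\cG^+/\Gamma}D\leq\frac{4K}{100}+101\cdot3100\,V\leq10^6V .
\]

For each tube $T\subset\HH$, let $u_T(x)=\dist(Fx,\HH\setminus T)$. This function is invariant under the stabilizer of $T$, and is supported on finitely many of its orbits. Since the tubes are disjoint, $\sum_T|u_T(x)-u_T(y)|\leq D(xy)$. Apply the second part of Corollary \ref{cor:cheeger}, and sum over orbits of tubes. We find that the distances from the points $Fx$ to the lifted thick part, summed over orbits of toggles, total at most $6\cdot10^6V$.

Choose $\iota x\in\cN$ equivariantly, as close as possible to $Fx$. The sum of $\dist(Fx,\iota x)$ over orbits is at most $6\cdot10^6V+0.1K\leq7\cdot10^6V$. As $\cG^+$ has valence at most $12$, its total length under $\iota$ is at most $10^6V+12\cdot7\cdot10^6V\leq10^8V$.
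\end{proof}

\section{Proof of main theorems}

\subsection{Counting flows}

We first treat the oriented case, with a smaller constant.

\begin{thm}\label{thm:oriented}
A closed oriented hyperbolic 3-manifold of volume $V$ carries at most $\exp(4\cdot10^9V)$ pseudo-Anosov flows without perfect fits, up to isotopy equivalence.
\end{thm}

\begin{proof}
The balls of radius $0.05$ about the points of $\cN$ are disjoint, and each has volume greater than $5.2\cdot10^{-4}$. So $\cN$ has $n_0\leq2000V$ orbits, and every $z\in\cN$ satisfies
\begin{equation}\label{eq:net}
\sum_{z'\in\cN}e^{-3\dist(z,z')}\leq\frac{e^{0.15}I}{5.2\cdot10^{-4}}\leq4000 .
\end{equation}
Fix orbit representatives $z_1,\dots,z_{n_0}$.

\emph{The code of a flow.} Given $\phi$, choose bridges and $\iota$ as in Proposition \ref{prop:short}. For $z\in\cN$, let $X_0(z)$ be the set of inward prongs of the toggles in $\iota^{-1}(z)$. Enlarge it to $X(z)$ as in Lemma \ref{lem:word}. An \emph{occurrence} of a prong $\alpha$ is a pair $(z,\alpha)$ with $\alpha\in X(z)$. It is \emph{main} if $\alpha\in X_0(z)$. There are at most $24K$ orbits of occurrences.

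We join certain occurrences of the same prong by \emph{links}:
\begin{itemize}
\item for a run $xy$ in the ladder of $\alpha$, link $(\iota x,\alpha)$ to $(\iota y,\alpha)$;
\item for a bridge $xy$ from the ladder of $\alpha$ to that of $\alpha^+$, link $(\iota x,\alpha^+)$ to $(\iota y,\alpha^+)$.
\end{itemize}
Discard repeated links and links with equal ends. There remain at most $6K$ orbits of links, of total length at most $2\cdot10^8V$. For each pair of distinct points $z,z'\in\cN$ joined by a link, mark one of the links between them. This can be done equivariantly, since no nontrivial element of $\Gamma$ preserves $\{z,z'\}$.

For each $i$ in turn, write down the word that Lemma \ref{lem:word} assigns to $X(z_i)$. After the letter for $\alpha$, insert one \emph{link letter} for each link at $(z_i,\alpha)$. It records the point $z'\in\cN$ at the other end, and whether the link is marked. End the $i$-th word with a separator. The concatenation is the \emph{code} of $\phi$.

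\emph{The code determines the flow.} Since $\Gamma$ acts freely on $\cN$, the code gives the occurrences as a $\Gamma$-set, with their letters and their cyclic order at each $z$. For distinct $z,z'$, it tells us which occurrences at $z$ are linked to $z'$, and which at $z'$ are linked to $z$. The links match these two sets preserving cyclic order, because linked occurrences are the same prong. The marked link fixes the matching. So the code determines all the links.

Consider the equivalence relation generated by the links. Each class consists of occurrences of a single prong. Every prong has main occurrences, and they are all connected by the links along its ladder. So the prongs correspond bijectively to the classes containing a main occurrence.

For each main occurrence $(z,\alpha)$, Lemma \ref{lem:word} locates $(z,\alpha^+)$. For at least one main occurrence of each $\alpha$, a bridge puts $(z,\alpha^+)$ in the class corresponding to $\alpha^+$. Thus the code determines the map $\alpha\mapsto\alpha^+$. Finally, Lemma \ref{lem:word} gives the symbols of all toggles whose inward prongs are main at a common point of $\cN$. Every toggle $x$ has this property at $\iota x$. By Proposition \ref{prop:determine}, two flows with the same code are isotopically equivalent.

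\emph{Counting codes.} Give the separator weight $1/3$, and each of the $12$ prong letters weight $1/36$. In the $i$-th word, give a link letter pointing to $z'$ weight $e^{-3\dist(z_i,z')}/24000$. By \eqref{eq:net}, the letters available at any position have total weight at most $1$. Define the weight of a code as the product of the weights of its letters. A code ends at its $n_0$-th separator, so none is a proper prefix of another. Hence the weights of all codes sum to at most $1$.

A code has at most $24K$ prong letters and $12K$ link letters. The distances in its link letters sum to at most $4\cdot10^8V$. So minus the logarithm of its weight is at most
\[
n_0\log3+24K\log36+12K\log24000+12\cdot10^8V\leq4\cdot10^9V,
\]
using $K\leq10^7V$. There are therefore at most $\exp(4\cdot10^9V)$ codes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:tet}]
Flows without perfect fits are transitive. By \cite[Proposition 2.6]{BTZ}, two transitive flows whose lifts to a finite cover are isotopically equivalent are themselves isotopically equivalent. Passing to the orientation cover, Theorem \ref{thm:oriented} gives the bound $\exp(8\cdot10^9\vol(M))$ for every closed hyperbolic $M$. This proves Theorem \ref{thm:main}.

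A closed hyperbolic manifold triangulated by $t$ tetrahedra has volume at most $1.02\,t$, by straightening. This proves the corollary in the hyperbolic case. In general we may again pass to the orientation cover. If a flow without perfect fits is not the suspension of an Anosov diffeomorphism, the fundamental group is Gromov hyperbolic \cite{Fen}, and the manifold is hyperbolic by geometrization. In the suspension case there are at most two flows up to isotopy equivalence; see the proof of \cite[Theorem 5.9]{BTZ}.
\end{proof}

\subsection{Counting veering triangulations}

We need to compare isotopies before and after Dehn filling.

\begin{lem}\label{lem:fill}
Let $Q$ be an orientable cusped hyperbolic 3-manifold, and let $Q(s)$ be a closed hyperbolic Dehn filling. Suppose a homeomorphism $h$ of $Q(s)$ is isotopic to the identity and preserves the union of the cores. Then $h|_Q$ is isotopic to the identity.
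\end{lem}

\begin{proof}
By Mostow--Prasad rigidity and Waldhausen's theorem, $h|_Q$ is isotopic to an isometry. This isometry preserves $s$, so it extends to a homeomorphism of $Q(s)$ of finite order. The extension induces the same outer automorphism of $\pi_1(Q(s))$ as $h$, which is trivial. By Borel's theorem \cite{Bor}, a finite group acting faithfully on a closed aspherical manifold with centerless fundamental group injects into the outer automorphism group. So the extension is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:veering}]
Take any finite list of pairwise non-isotopic veering triangulations of $Q$. Choose long slopes $s$ that meet all their ladderpole curves at least three times. By Thurston's Dehn filling theorem, $Q(s)$ is hyperbolic, with volume less than $\vol(Q)$. Theorem \ref{thm:corr}(3) gives a flow without perfect fits on $Q(s)$ for each triangulation, whose singular orbits are the cores. By Theorem \ref{thm:corr}(2) and Lemma \ref{lem:fill}, these flows are isotopically inequivalent. Theorem \ref{thm:main} bounds the length of the list.
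\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By \cite[Section 8]{DR}, the Whitehead link complement has an $n$-fold cyclic cover $W_n$ with $2^{n+1}$ fibered faces. Its volume is less than $4n$. For each face, remove the singular orbits of the suspension flow from $W_n$, and take Agol's veering triangulation of the result \cite{Ago11}. Choose long slopes $s$ on the cusps of $W_n$ that meet all the resulting ladderpole curves at least three times. Fill along $s$ and put back the removed orbits. By Theorem \ref{thm:corr}(3), each face gives a flow without perfect fits on the hyperbolic manifold $W_n(s)$, whose volume is less than $4n$.

Suppose two of these flows are isotopically equivalent by $h$. The cores of the filling are orbits of both. In a flow without perfect fits, distinct closed orbits are never freely homotopic, even up to orientation. So $h$ preserves each core. By Lemma \ref{lem:fill}, it acts trivially on the homology of $W_n$. It also carries one veering triangulation to the other. The surfaces carried by such a triangulation, with their punctures at the removed orbits filled in, span the cone over its fibered face \cite{LMT24}. Hence the two faces coincide.
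\end{proof}

\section{Discussion and further questions}

\subsection{The growth rate}

Let $P(V)$ be the largest number of isotopy equivalence classes of pseudo-Anosov flows without perfect fits on a closed hyperbolic 3-manifold of volume at most $V$. We have shown that, for large $V$,
\[
2^{V/4}\leq P(V)\leq\exp(10^{10}V).
\]

\begin{quest}
Does $\frac1V\log P(V)$ converge, and if so, to what?
\end{quest}

\subsection{Flows with perfect fits}

Our results do not bound the number of all pseudo-Anosov flows. A transitive flow with perfect fits gives a veering triangulation after further orbits are drilled out, and Theorem \ref{thm:veering} applies to the drilled manifold. However, the argument does not control the volume of that manifold in terms of $\vol(M)$. Lemmas \ref{lem:sparse} and \ref{lem:sing} both rely on every drilled orbit having at least three prongs.

\end{document}
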